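\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newcommand{\R}{\mathbb R}\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\bF}{\mathbf F}\newcommand{\D}{\mathsf D}
\newcommand{\cR}{\mathcal R}\newcommand{\cD}{\mathcal D}\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}\newcommand{\cU}{\mathcal U}\newcommand{\cC}{\mathcal C}
\newcommand{\Loc}{\mathrm{Loc}}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{setting}[lemma]{Setting}

\begin{document}
\title{\textbf{Strong convergence rates for truncated exponential Euler approximations of singular stochastic reaction-diffusion equations in the full subcritical regime}}
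\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The exponential Euler scheme diverges strongly for the one-dimensional stochastic Allen-Cahn equation, and it is known that truncating or taming the nonlinearity restores convergence. For polynomial reaction-diffusion equations that have to be renormalised, published strong rates for time-stepping schemes appear to be confined to the case in which Wick ordering suffices. We prove that an explicit, fully discrete, truncated exponential Euler scheme converges in every $L^p(\Omega)$, with an explicit polynomial rate, throughout the subcritical regime. The result holds for every dimension, every fractional Laplacian of order at most two, and every dissipative odd polynomial for which the equation with space-time white noise is singular and subcritical. The coupling constant, the time horizon, and the number of counterterms are unrestricted. In an explicit range of Sobolev norms the rate is exact and cannot be improved by any method that uses the same Wiener increments.
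\end{abstract}
\tableofcontents

\section{Introduction}

Reaction-diffusion equations with a polynomial nonlinearity and space-time white noise describe fluctuating order parameters in statistical mechanics. They are also the Langevin dynamics through which Euclidean quantum field theories are constructed and sampled (see Parisi \& Wu \cite{PW} and Mourrat \& Weber \cite{MW}). Their solutions have to be computed numerically, and their nonlinearities grow too fast for the classical error analysis. In one space dimension much is known. Strong rates can be found, e.g., in \cite{BJ,BGJK,Wang} for truncated and tamed explicit schemes, in \cite{BCH,LQ} for splitting and implicit schemes, and in \cite{DGK,AGK} for schemes of higher order.

Some modification of the basic explicit scheme is necessary. For ordinary stochastic equations this was shown in \cite{HJK}. For partial differential equations it is due to Beccari, Hutzenthaler, Jentzen, Kurniawan, Lindner \& Salimova \cite[Theorem~1.2]{BHJKLS}, whose result contains the following statement. We write $\T^d=(\R/\Z)^d$, $\Pi_M$ for the projection onto the Fourier modes $k\in\Z^d$ with $|k|\le M$, and $(W_t)_{t\in\R}$ for a cylindrical Wiener process on $L^2(\T^d)$ with $W_0=0$.

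\begin{theorem}\label{thm:old}
Let $d=1$, $T>0$, $\xi\in C^\infty(\T)$, and let $P$ be a real polynomial of degree at least two. For $N\in\N$ and $h=T/N$ let $Y_0=\Pi_N\xi$ and $Y_{n+1}=\Pi_Ne^{h\Delta}(Y_n+hP(Y_n)+W_{(n+1)h}-W_{nh})$. Then $\E\|Y_N\|_{L^2}^p\to\infty$ as $N\to\infty$ for every $p>0$.
\end{theorem}

The equations of field theory pose a second difficulty. They have the form
\begin{equation}\label{eq:spde}
\partial_tX=-(-\Delta)^{\sigma/2}X-\lambda X^q+(\text{odd terms of lower degree})+\dot W\qquad\text{on }\T^d
\end{equation}
with $d\ge\sigma$. The solution is then a distribution, and the lower coefficients have to diverge as a regularisation is removed. The local solution theories \cite{Hairer,CH,BCCH,Duch} apply when the equation is \emph{subcritical}, which here means $(q-1)(d-\sigma)<2\sigma$. For global a priori bounds see \cite{MW,MoW,CMW,DGR,EW,CG}.

Numerical analysis has reached only a small part of this regime. For $d=\sigma=2$, where Wick ordering is the only renormalisation, Ma \& Zhu \cite{MZ} obtained a rate for Galerkin approximations, and Ma, Wang \& Yang \cite{MWY} obtained a strong rate for a tamed exponential Euler scheme. Beyond that case we are aware of convergence theorems in probability for lattice approximations of particular equations \cite{HM,ZZ,BN}, and of an analytic framework for discretisations \cite{EH}. These works give no moment bound for the error of a time-stepping scheme. Such a bound does not follow from continuity of the solution map, because the resulting Lipschitz constants are exponentials of high powers of the noise. Theorem~\ref{thm:old} also shows that convergence on likely events is not enough.

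The main result of this article, Theorem~\ref{thm:main} in Section~\ref{sec3}, gives a strong rate for a truncated version of the scheme of Theorem~\ref{thm:old} in the whole singular subcritical regime. The next theorem illustrates it. Here $S_t=e^{-t(-\Delta)^{\sigma/2}}$, and $\varrho_h$ is the spatial periodisation of $h^{-1-d/\sigma}\varrho(t/h,x/h^{1/\sigma})$, where $\varrho\in C_c^\infty(\R^{1+d})$ is even in $x$ and has integral one.

\begin{theorem}\label{thm:intro}
Let $d\in\N$, let $\sigma\in(0,2]$ with $\sigma\le d$, let $q\ge3$ be odd, and assume that $(q-1)(d-\sigma)<2\sigma$. Let $a=(d-\sigma)/2$, $\lambda,T>0$, and $\xi\in C^\infty(\T^d)$. Let $\theta_0>0$ be the number, and $\tilde P_h,P_h$ the deterministic odd polynomials with leading term $-\lambda y^q$, that are defined in Setting~\ref{set1}. For $h\in(0,\frac12]$ let $X^h$ solve
\begin{equation}\label{eq:mol}
\partial_tX^h=-(-\Delta)^{\sigma/2}X^h+\tilde P_h(X^h)+\varrho_h*\dot W,\qquad X^h_0=\xi,
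\end{equation}
let $M=\lceil(h^{-1}|\ln h|^2)^{1/\sigma}\rceil$, and let $Y^h_0=\Pi_M\xi$ and
\begin{equation}\label{eq:scheme}
Y^h_{n+1}=\Pi_MS_h\Big(Y_n^h+h\,\mathbf 1_{\{\|Y^h_n\|_{L^2}\le1/h\}}P_h(Y_n^h)+W_{(n+1)h}-W_{nh}\Big).
\end{equation}
Then the following holds for every $p\in[2,\infty)$.
\begin{enumerate}[(i)]
\item For $t\in[0,T]$ and $\beta>a$, the limit $X_t=\lim_{h\to0}X_t^h$ exists in $L^p(\Omega;H^{-\beta})$.
\item For $\beta\in(a,a+\sigma\theta_0)$ there are $c,C>0$ such that for all large $N$ and $h=T/N$,
\[
cN^{-\frac{\beta-a}{\sigma}}\le\inf_Z\|X_T-Z\|_{L^p(\Omega;H^{-\beta})}\le\max_{0\le n\le N}\|X_{nh}-Y^h_n\|_{L^p(\Omega;H^{-\beta})}\le CN^{-\frac{\beta-a}{\sigma}}.
\]
The infimum is over all $H^{-\beta}$-valued measurable functions $Z$ of $W_h,\dots,W_{Nh}$.
\end{enumerate}
\end{theorem}

Item (i) is part of Theorem~\ref{thm:main}, and Item (ii) is Corollary~\ref{cor:sharp}. The limit in (i) is what is usually meant by the renormalised solution of \eqref{eq:spde}. For $d=\sigma=2$ and any odd $q$ it is the $P(\Phi)_2$ dynamics, and $\theta_0=1/2$. For $d=q=3$ and $\sigma=2$ it is the three-dimensional stochastic Allen-Cahn equation, that is, the $\Phi^4_3$ dynamics, and $\theta_0=1/4$. For $d=q=3$ and $\sigma\in(3/2,2)$ it is the fractional $\Phi^4_3$ dynamics of \cite{DGR,EW}. In this last case counterterms occur at $\lfloor\sigma/(2\sigma-3)\rfloor$ orders of perturbation theory, so no fixed list of stochastic estimates can cover the whole range.

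The coefficients of $P_h$ are given by a finite recursion of Gaussian expectations. We do not study the cost of evaluating them, and we do not claim that $\theta_0$ is the best rate in weaker norms.

The proof has three parts.
\begin{itemize}
\item We regard the time step as an ultraviolet cutoff. Above the time scale $h$, \eqref{eq:mol} and \eqref{eq:scheme} follow the same renormalisation flow, and this flow contracts their difference. Effective forces and the flow of their cumulants are taken from Duch \cite{Duch}, who builds on Polchinski \cite{Pol} and Kupiainen \cite{Kup}. We adapt the method to discrete time and to forces that are switched on and off abruptly. Switching on allows deterministic initial data. Switching off yields estimates at a fixed time.
\item We prove an a priori bound for the scheme. The scheme has no maximum principle, but its large-scale part almost has one. Separating small and large scales in this way goes back to Moinat \& Weber \cite{MoW}; see \cite{CG} for the reduction to small noise.
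\item We show that the error is amplified only by a factor $s^{-C}$ for each time window of length $s$ in which the noise is atypical. The product of these factors has all moments. Related counting arguments were used for linearised flows in \cite{CLL,DHYZ}.
\end{itemize}
The lower bound follows the idea of Davie \& Gaines \cite{DG}, and truncation by an indicator appears in \cite{JP,BJ}. No result from the theory of singular equations is used without proof.

Section~\ref{sec2} contains the probabilistic estimates. Its main result is Proposition~\ref{prop:cum}, from which Lemma~\ref{lem:bad} and Corollary~\ref{cor:count} derive bounds for atypical windows. Section~\ref{sec3} contains the pathwise estimates and the proof of Theorem~\ref{thm:main}.

\section{Moment bounds for renormalised effective forces}\label{sec2}

We begin with the renormalisation constants.

\begin{setting}\label{set1}
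Let $d,\sigma,q,a,\lambda,T,\xi$ be as in Theorem~\ref{thm:intro}. Let $\alpha_0=a/\sigma$, $\delta_0=1-(q-1)\alpha_0\in(0,1]$, $\mathcal I=\N\times\{1,3,\dots,q-2\}$, and
\[
\cR=\{(i,k)\in\mathcal I\colon i\delta_0+(k-1)\alpha_0\le1\},\qquad
\theta_0=\tfrac12\min_{(i,k)\in\mathcal I\setminus\cR}\big(i\delta_0+(k-1)\alpha_0-1\big).
\]
Let $\mathfrak a_{i,k}\in\R$, $(i,k)\in\cR$, be arbitrary. Let $\Gamma(t,\cdot)$ be the kernel of $S_t$ for $t>0$, and let $\Gamma(t,\cdot)=0$ for $t\le0$. Let $\eta$ be smooth and nonincreasing with $\eta=1$ on $(-\infty,1]$ and $\eta=0$ on $[2,\infty)$. Let $G$ and $G_\tau$ be the convolutions on $\R\times\T^d$ with $\Gamma(t,x)$ and $\eta(t/\tau)\Gamma(t,x)$. A \emph{regularisation} is one of the pairs
\begin{align*}
(\mathrm{Mol}_h)\colon\quad&\mu=dt\,dx,&&\zeta=\varrho_h*\dot W,\\
(\mathrm{Eul}_h)\colon\quad&\textstyle\mu=h\sum_{n\in\Z}\delta_{nh}\otimes dx,&&\textstyle\zeta=\sum_{n\in\Z}\delta_{nh}\otimes(W_{(n+1)h}-W_{nh}).
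\end{align*}
With a formal variable $g$ and $c_{1,q}=-\lambda$, let
\[
\bF(\phi)=\zeta+\textstyle\sum_{(i,k)\in\cR\cup\{(1,q)\}}g^ic_{i,k}\,\phi^k\mu .
\]
The \emph{effective force} $\bF_\tau(\phi)=\sum_{i\ge0}\sum_{k\ge0}g^iF_\tau^{i,k}(\phi,\dots,\phi)$, with $F^{i,k}_\tau$ symmetric and $k$-linear, is the formal power series that solves
\begin{equation}\label{eq:eff}
\bF_\tau(\phi)=\bF\big(\phi+G_\tau\bF_\tau(\phi)\big).
\end{equation}
The constants $c_{i,k}$ are determined by
\begin{equation}\label{eq:ren}
\E F_1^{i,k}(1,\dots,1)=\mathfrak a_{i,k}\,\mu,\qquad(i,k)\in\cR.
\end{equation}
The polynomial $\sum c_{i,k}y^k$ is called $\tilde P_h$ for $(\mathrm{Mol}_h)$ and $P_h$ for $(\mathrm{Eul}_h)$.
\end{setting}

Equation \eqref{eq:eff} is solved recursively in $i$, starting from $F_\tau^{0,0}=\zeta$. Each $F^{i,k}_\tau$ is a finite sum over rooted trees. Their inner vertices carry constants $c_{i',k'}$ and factors $\phi$, their edges carry $G_\tau$, and their remaining leaves carry $\zeta$. It vanishes unless $k\le n_i:=i(q-1)+1$, and it is deterministic if $k=n_i$. Its value at time $t$ depends only on $\phi$ in $[t-2i\tau,t]$ and on the increments of $W$ within distance $O(\tau+h)$ of $t$.

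We order indices by increasing $i$ and, for fixed $i$, by decreasing $k$. The left side of \eqref{eq:ren} is $c_{i,k}\mu$ plus a constant multiple of $\mu$ that involves earlier constants only. So \eqref{eq:ren} has exactly one solution. The numbers $\mathfrak a_{i,k}$ are the finite parts of the lower coefficients in \eqref{eq:spde}. For example, changing the last of them adds an arbitrary linear term to the drift.

Next we fix exponents. Note that $0<2\theta_0\le\delta_0$. Fix $\theta\in(0,\theta_0)$ and put $b=1/(q-1)$. For $\alpha>\alpha_0$ let $\delta=1-(q-1)\alpha$ and
\[
e(i,n,k)=i\delta+k\alpha-n(1+\alpha)+(n-1)(1+d/\sigma).
\]
Choose $\alpha$ close to $\alpha_0$, $\omega<1$ close to $1$, and $\gamma\in(0,b-\alpha)$ close to $b-\alpha$, so that
\begin{align}
&2\theta-\omega<e(i,1,k)<0&&\text{for }(i,k)\in\cR,\label{eq:e1}\\
&e(i,1,k)>2\theta&&\text{for }i\ge1\text{ and odd }k\le n_i\text{ with }(i,k)\notin\cR\cup\{(1,q)\},\label{eq:e2}\\
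&e(i,n,k)>2\theta&&\text{for }i\ge1,\ n\ge2,\label{eq:e3}\\
&q\gamma-\theta>b-\alpha_0.\label{eq:e4}
\end{align}
This is possible for the following reasons. On $\cR$, the number $e(i,1,k)=i-1-\alpha(n_i-k)$ is strictly decreasing in $\alpha$ and lies in $[\delta_0-1,0]$ at $\alpha=\alpha_0$. In \eqref{eq:e2}, the case $k<q$ follows from the definition of $\theta_0$, and $e\ge\delta$ if $k\ge q$. In \eqref{eq:e3}, $e\ge\delta-2(\alpha-\alpha_0)$. Finally, $(q-1)(b-\alpha_0)=\delta_0>\theta$.

Until Proposition~\ref{prop:pair} we compare two regularisations built from the same $W$. Number $0$ is $(\mathrm{Mol}_h)$. Number $1$ is either $(\mathrm{Eul}_h)$ or $(\mathrm{Mol}_{h'})$ with $h'\in[h/2,h]$. A superscript $\iota\in\{0,1\}$ distinguishes them, and $\D$ denotes the value for $\iota=1$ minus the value for $\iota=0$. We also fix $t_*\in(0,T]$. The \emph{switched} effective forces are obtained by multiplying $\mu$ and $\zeta$ by $\mathbf 1_{[0,t_*)}(t)$ while keeping the constants $c_{i,k}$. The original ones are called \emph{stationary}.

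Constants in $\lesssim$ and $O(\cdot)$ never depend on $h,h',t_*$ or on the scales. We write $O(h^\infty)$ for a quantity that is $O(h^j)$ for every $j$. Put $s_0=h/4$, $\ell_\tau=\tau^{1/\sigma}$, and $\partial_\tau^\nu=(\tau\partial_t)^{\nu_0}(\ell_\tau\partial_x)^{\nu'}$ for $\nu=(\nu_0,\nu')$. We use the standard bounds for stable and Gaussian kernels,
\begin{equation}\label{eq:heat}
|\partial_\tau^\nu\Gamma(t,x)|\lesssim\ell_\tau^{-d}(1+|x|/\ell_\tau)^{-d-\sigma}\qquad\text{for }t\asymp\tau\lesssim1,
\end{equation}
where $|x|$ is the distance to $0$ in $\T^d$.

We have $G_\tau=G_{s_0}+\int_{s_0}^\tau K_s\,ds/s$, where $K_s$ has the kernel $-(t/s)\eta'(t/s)\Gamma(t,x)$. Identifying operators with kernels, we see that $G_{s_0}$ and $K_s$ are even in $x$, that they vanish outside $0<t\le2s_0$ and $s\le t\le2s$ respectively, and that for $|\nu|\le4$,
\begin{equation}\label{eq:K}
|\partial_s^\nu K_s|\lesssim\ell_s^{-d},\quad
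\sup_t\int|\partial_s^\nu K_s|\Big(1+\frac{|x|}{\ell_s}\Big)^{\sigma\omega}dx\lesssim1,\quad
\iint|G_{s_0}|\Big(1+\frac{|x|}{\ell_{s_0}}\Big)^{\sigma\omega}dx\,dt\lesssim h .
\end{equation}
Any family of kernels with these properties is called \emph{admissible}. It defines effective forces and constants $c_{i,k}$ through \eqref{eq:eff} and \eqref{eq:ren}.

\subsection{Contraction and localisation of forms}

For $s\in[s_0,1]$, a \emph{form of range $s$} is a pair $V=(V^{\rm sw},V^{\rm st})$ of signed Radon measures in variables $z_l=(t_l,x_l)\in\R\times\T^d$, $1\le l\le N$, with the following properties.
\begin{itemize}
\item Both measures are invariant under simultaneous translation and simultaneous reflection of the $x_l$, and are supported in $\max_l|t_l-t_1|\le Cs$.
\item $V^{\rm st}$ is invariant under the simultaneous time shift by $h$.
\item $V^{\rm sw}=V^{\rm st}$ for $t_1\in[Cs,t_*-Cs]$, and $V^{\rm sw}=0$ for $t_1\notin[-Cs,t_*+Cs]$.
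\end{itemize}
Let $w_\tau=(1+\max_{l,l'}|x_l-x_{l'}|/\ell_\tau)^{\sigma\omega}$. A smooth function $H$ is a \emph{$\tau$-test} if its support in $t_1$ lies in an interval of length $\tau$ and $|\partial_\tau^{\nu_1}\cdots\partial_\tau^{\nu_N}H|\le w_\tau$ for all $|\nu_l|\le2$, where $\partial_\tau^{\nu_l}$ acts on $z_l$. For $\tau\in[s,1]$ put
\[
\|V\|_\tau=\tau^{-1}\sup\big\{|V^{\rm sw}(H)|\vee|V^{\rm st}(H)|\colon H\text{ is a $\tau$-test}\big\}.
\]
Since the range in time is $O(\tau)$, permuting the variables changes this norm by a bounded factor only.

Let $\vartheta$ be a smooth probability density of time scale $s$, and let $\Theta(t)=V^{\rm st}(\vartheta(t_1-t))$. This function is $h$-periodic and $|\Theta|\lesssim\|V\|_s$. Its mean $c(V)$ does not depend on $\vartheta$. Let $\Loc$ be the form $H\mapsto\int H(z,\dots,z)\,dz$, with the integral taken over $[0,t_*)\times\T^d$ and $\R\times\T^d$ respectively.

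\begin{lemma}\label{lem:forms}
Let $V,V'$ be forms of range $s$, let $\tau\in[s,1]$, and let $K_s$ be admissible. Then
\begin{enumerate}[(i)]
\item $\|V\|_\tau\lesssim\|V\|_s$,
\item if $V$ has at least three variables, integrating two of them against $K_s(z-z')$ gives a form with $\|\cdot\|_s\lesssim s^{-d/\sigma}\|V\|_s$,
\item integrating one variable of $V$ and one of $V'$ in $V\otimes V'$ against $K_s(z-z')$, with at least one variable left, gives a form with $\|\cdot\|_s\lesssim s\|V\|_s\|V'\|_s$, and
\item $\|V-c(V)\Loc\|_\tau\lesssim(s/\tau)^\omega\|V\|_s$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:forms}]
A partition of unity in $t_1$ splits a $\tau$-test into $O(\tau/s)$ bounded multiples of $s$-tests. This gives (i). If $H$ is an $s$-test, then $\ell_s^dK_s(z-z')H$ is a bounded multiple of an $s$-test in the larger set of variables. This gives (ii).

For (iii), the invariance of $V'$ allows us to average $K_s(z-z')H$ over the spatial translations of the variables of $V'$. The weight of all variables is at most the product of the weights of the two groups and $(1+|x-x'|/\ell_s)^{\sigma\omega}$. By \eqref{eq:K}, the average and its scaled derivatives are therefore bounded by a multiple of the product of the two weights. All times can be confined to an interval of length $O(s)$ by a smooth cutoff. Applying first $V'$ and then $V$ gives the bound $s^2\|V\|_s\|V'\|_s$, which proves (iii).

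For (iv), let $H$ be a $\tau$-test. After averaging we may assume that $H$ is translation invariant and even in space. Its spatial gradient then vanishes where $x_1=\dots=x_N$. Put $\bar H(t)=H((t,0),\dots,(t,0))$ and $R=\max|x_l-x_{l'}|$.

We claim that, where all $|t_l-t|\lesssim s$, the function $H-\bar H(t)$ and the derivatives in the definition of an $s$-test are $O((s/\tau)^\omega w_s)$. If $R\ge\ell_\tau$, this follows from $w_\tau\lesssim(s/\tau)^\omega w_s$. If $R\le\ell_\tau$, Taylor's formula bounds them by a multiple of
\[
s/\tau+\big((\ell_s+R)/\ell_\tau\big)^2\lesssim\big((\ell_s+R)/\ell_\tau\big)^{\sigma\omega}=(s/\tau)^\omega w_s .
\]
Now write $V^{\rm sw}(H)=\int V^{\rm sw}(\vartheta(t_1-t)H)\,dt$. The integrand is $O(\|V\|_s)$ and is supported in an interval of length $O(\tau)$. The times within $O(s)$ of $0$ or $t_*$ contribute $O(s\|V\|_s)$. For the other times the claim applies, and we get
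\[
V^{\rm sw}(H)=\int_0^{t_*}\Theta(t)\bar H(t)\,dt+O\big(\tau(s/\tau)^\omega\|V\|_s\big).
\]
Since $\Theta$ is $h$-periodic and $\bar H$ has total variation $O(1)$, replacing $\Theta$ by $c(V)$ costs $O(h\|V\|_s)$, and $h\le4s$. The argument for $V^{\rm st}$ is the same, without boundary times.
\end{proof}

\subsection{Bounds for the cumulants of effective forces}

For $\pi=(\iota_1,\iota_2)\in\{0,1\}^2$ consider the formal series
\[
V_\tau^\pi=\log\E\exp\big(\langle\bF^{\iota_1}_\tau(\phi_1),\psi_1\rangle+\langle\bF^{\iota_2}_\tau(\phi_2),\psi_2\rangle\big),
\]
where the two forces are expanded in separate variables $g_1,g_2$. We write $V_\tau^{\pi,i,n,k}$ for any one of its coefficients of total degree $i$ in $(g_1,g_2)$, $n\ge1$ in $(\psi_1,\psi_2)$, and $k$ in $(\phi_1,\phi_2)$. Such a coefficient is a finite sum of joint cumulants of $n$ trees. Cumulants of independent groups vanish, so its switched and stationary versions make up a form of range $\tau$ in $n+k$ variables. It vanishes if $k>qi$. By the symmetry $W\mapsto-W$ it also vanishes if $n+k$ is odd. For $i=0$ only $(n,k)=(2,0)$ occurs.

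\begin{prop}\label{prop:cum}
Assume Setting~\ref{set1}. For every admissible family, all $\pi,i,n,k$, and $\tau\in[s_0,1]$,
\begin{equation}\label{eq:cum}
\|V_\tau^{\pi,i,n,k}\|_\tau\lesssim\tau^{e(i,n,k)},\qquad
\|V_\tau^{\pi,i,n,k}-V_\tau^{(0,0),i,n,k}\|_\tau\lesssim(h/\tau)^{2\theta}\tau^{e(i,n,k)} .
\end{equation}
Moreover, $|c_{i,k}|\lesssim h^{e(i,1,k)}$ for both regularisations. The constants depend on the family only through those in \eqref{eq:K}.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:cum}]
\emph{Step 1: the flow.} Differentiation of \eqref{eq:eff} gives $\tau\partial_\tau\bF_\tau(\phi)=D\bF_\tau(\phi)[K_\tau\bF_\tau(\phi)]$. Let
\[
\mathcal L_\tau=\sum_{l=1}^2\iint K_\tau(z-z')\frac{\delta}{\delta\phi_l(z)}\frac{\delta}{\delta\psi_l(z')}.
\]
This operator annihilates $\langle\bF_\tau(\phi_l),\psi_l\rangle$, because the force at $z'$ does not depend on the field at later times. Hence $\tau\partial_\tau e^{V_\tau^\pi}=\mathcal L_\tau e^{V_\tau^\pi}$, that is,
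\begin{equation}\label{eq:flow}
B_\tau^\pi:=\tau\partial_\tau V^\pi_\tau=\mathcal L_\tau V^\pi_\tau+\sum_{l=1}^2\iint K_\tau(z-z')\frac{\delta V^\pi_\tau}{\delta\phi_l(z)}\frac{\delta V^\pi_\tau}{\delta\psi_l(z')}.
\end{equation}
In the coefficient $(i,n,k)$, the first term involves the index $(i,n+1,k+1)$. The second involves pairs $(i_1,n_1,k_1+1)$ and $(i_2,n_2+1,k_2)$, where $(i_1,n_1,k_1)+(i_2,n_2,k_2)=(i,n,k)$ and $i_1\ge1$. If $i_1=i$, then $k_1=k$. Thus all these indices precede $(i,k)$ in our order, and we may argue by induction. We have
\[
e(i,n+1,k+1)-d/\sigma=e(i,n,k)=e(i_1,n_1,k_1+1)+e(i_2,n_2+1,k_2)+1.
\]
Drop the indices and write $e=e(i,n,k)$. The induction hypothesis and Lemma~\ref{lem:forms}(ii),(iii) give
\begin{equation}\label{eq:B}
\|B_s^\pi\|_s\lesssim s^e,\qquad\|B_s^\pi-B_s^{(0,0)}\|_s\lesssim(h/s)^{2\theta}s^e .
\end{equation}

\emph{Step 2: the initial scale.} We show that $\|V^\pi_{s_0}\|_{s_0}\lesssim h^e$, leaving out the single term $c_{i,k}\int\psi\phi^kd\mu$ if $n=1$ and $(i,k)\in\cR$. All other terms contain only earlier constants or $c_{1,q}$.

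For $(\mathrm{Eul}_h)$ we have $\bF_{s_0}=\bF$, because $G_{s_0}$ vanishes at all time lags in $h\Z$. The covariance of the Euler noise with itself is $\int\psi\psi'd\mu$. It has norm $O(1)$ and occurs only for $i=0$. Every other covariance of two noises has a density $O(h^{-1-d/\sigma})$ with respect to the product of the two measures $\mu$, and has range $O(h)$ in time and $O(\ell_h)$ in space.

By Wick's formula, a cumulant of $n$ trees is a sum over those pairings of the noise leaves that connect the trees. Select $n-1$ pairs that connect them. Together with the edges of the trees they form a spanning tree. Integrate along it, distributing the weight $w_{s_0}$ over its edges, and bound the other pairs by their suprema. Each edge $G_{s_0}$ then contributes $h$. Each noise leaf contributes $h^{-1-\alpha_0}\le h^{-1-\alpha}$. Each selected pair contributes an additional $h^{1+d/\sigma}$. Since $|c_{i',k'}|\lesssim h^{e(i',1,k')}$, induction over the depth shows that a tree of order $i'$ with $k'$ factors $\phi$ contributes $h^{i'\delta+k'\alpha-1-\alpha}$. The total is $h^e$.

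\emph{Step 3: the indices $(0,2,0)$ and $(1,1,q)$.} These coefficients are the covariances of the noises and $-\lambda\int\psi\phi^qd\mu$. They do not depend on $\tau$, their norms at $s_0$ are $O(1)$, and $c(V^\pi)$ does not depend on $\pi$. As $e\le0$ and $\omega>2\theta$, Lemma~\ref{lem:forms}(i),(iv) proves \eqref{eq:cum}.

\emph{Step 4: the indices in \eqref{eq:e2} and \eqref{eq:e3}.} Use $V_\tau=V_{s_0}+\int_{s_0}^\tau B_s\,ds/s$, Lemma~\ref{lem:forms}(i), and \eqref{eq:B}. The two norms in \eqref{eq:cum} are bounded by multiples of $h^e+\int_{s_0}^\tau s^{e-1}ds$ and $h^e+h^{2\theta}\int_{s_0}^\tau s^{e-2\theta-1}ds$. This suffices because $e>2\theta$.

\emph{Step 5: $n=1$ and $(i,k)\in\cR$.} A nonzero coefficient of this kind involves only one of the two forces. By \eqref{eq:ren},
\[
c(V_\tau^\pi)=\mathfrak a_{i,k}-\int_\tau^1c(B^\pi_s)\,\frac{ds}s .
\]
Since $e<0$, \eqref{eq:B} gives $|c(V_\tau^\pi)|\lesssim\tau^e$ and $|c(V_\tau^\pi-V_\tau^{(0,0)})|\lesssim(h/\tau)^{2\theta}\tau^e$. The case $\tau=s_0$ and Step 2 show that $|c_{i,k}|\lesssim h^e$, and hence that $\|V_{s_0}^\pi\|_{s_0}\lesssim h^e$. By Lemma~\ref{lem:forms}(iv),
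\[
\|V_\tau-c(V_\tau)\Loc\|_\tau\lesssim(h/\tau)^\omega\|V_{s_0}\|_{s_0}+\int_{s_0}^\tau(s/\tau)^\omega\|B_s\|_s\,\frac{ds}s
\]
for $V=V^\pi$ and for $V=V^\pi-V^{(0,0)}$. Since $e+\omega>2\theta$, this proves \eqref{eq:cum} and closes the induction.
\end{proof}

\subsection{Upper bounds for the probabilities of certain rare events}

From now on all forces, $\mu$, and $\zeta$ are the switched ones. Let $r=d+4$ and $\cD=\{2^js_0\colon j\ge0\}\cap(0,1]$. A \emph{$\tau$-bump} is a smooth function $\psi$, supported in the product of a time interval of length $\tau$ and a ball of radius $\ell_\tau$, with $|\partial_\tau^\nu\psi|\le\tau^{-1}\ell_\tau^{-d}$ for $|\nu|\le r$. For a time interval $J$, which may be a point in the first definition, put
\[
|\phi|_{\tau,J}=\tau^b\max_{|\nu|\le r}\sup_{J\times\T^d}|\partial_\tau^\nu\phi|,\qquad
[f]_{\tau,J}=\tau^{1+b}\sup_\psi|\langle f,\psi\rangle|,
\]
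where $\psi$ ranges over the $\tau$-bumps supported in $J\times\T^d$. Partitions of unity give two facts. First,
\begin{equation}\label{eq:double}
[f]_{2\tau,J}\le C_1[f]_{\tau,J}\qquad\text{with }C_1=C_1(d,\sigma,q)\ge1.
\end{equation}
Second, let $\psi$ be supported in $J\times\T^d$ with $|J|\lesssim\tau$, and suppose that for some $x_0$ and some $\ell\gtrsim\ell_\tau$ we have $|\partial_\tau^\nu\psi|\lesssim\ell^{-d}(1+|x-x_0|/\ell)^{-d-\sigma}$ for $|\nu|\le r$. Then
\begin{equation}\label{eq:test}
|\langle f,\psi\rangle|\lesssim\tau^{-b}[f]_{\tau,J}.
\end{equation}
Fix an integer $I$ that exceeds every $i$ occurring in $\cR$ and is so large that $\bar n:=n_{I+1}$ satisfies
\begin{equation}\label{eq:I}
2^{\gamma\bar n-\theta}\ge4C_1 .
\end{equation}
A \emph{window of scale} $\tau\in\cD$ is an interval $J=[j\tau,(j+2)\tau]$ with $j\in\Z$. It is \emph{good} if for $\iota\in\{0,1\}$, $i\le I$, $k\le n_i$, and all $\phi_l$ with $|\phi_l|_{\tau,\R}\le1$,
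\begin{equation}\label{eq:good}
\begin{split}
[F_\tau^{\iota,i,k}(\phi_1,\dots,\phi_k)]_{\tau,J}&\le C_0\,\tau^{\gamma(n_i-k)},\\
[\D F_\tau^{i,k}(\phi_1,\dots,\phi_k)]_{\tau,J}&\le C_0\,(h/\tau)^\theta\tau^{\gamma(n_i-k)} .
\end{split}
\end{equation}
For $\tau=s_0$ we also require $|\zeta|\le s_0^{\gamma-1-b}$ on $J\times\T^d$ for each mollified noise. All other windows are \emph{bad}. A window that does not meet $[0,t_*]$ is good.

\begin{lemma}\label{lem:bad}
Assume Setting~\ref{set1}. There are $C_0,C,c>0$ such that every window of scale $\tau$ is bad with probability at most $C\exp(-\tau^{-c})$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:bad}]
\emph{Step 1: fixed arguments.} Fix a $\tau$-bump $\psi$ and deterministic $\phi_l$ with $|\phi_l|_{\tau,\R}\le1$. Let $A^\iota=\tau^{1+b}\langle F_\tau^{\iota,i,k}(\phi_1,\dots,\phi_k),\psi\rangle$. The mean of $A^\iota$ is given by a coefficient of index $(i,1,k)$. The covariance of $A^{\iota_1}$ and $A^{\iota_2}$ is given by a coefficient of $V_\tau^{(\iota_1,\iota_2)}$ of index $(2i,2,2k)$. Averaging the test function over spatial translations gains a factor $\ell_\tau^d$ in both cases. Moreover,
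\[
e(2i,2,2k)-1-d/\sigma=2e(i,1,k),\qquad e(i,1,k)+1+b-kb=(b-\alpha)(n_i-k).
\]
Apply Proposition~\ref{prop:cum}, and write $\E|\D A|^2$ as a signed sum of the differences $\E[A^{\iota_1}A^{\iota_2}]-\E[A^0A^0]$. This gives
\begin{equation}\label{eq:L2}
\|A^\iota\|_{L^2(\Omega)}+(\tau/h)^\theta\|\D A\|_{L^2(\Omega)}\lesssim\tau^{(b-\alpha)(n_i-k)}.
\end{equation}
Only two derivatives of each argument were used, and \eqref{eq:L2} holds for every admissible family.

\emph{Step 2: localisation of the edges.} For a smooth even function $\chi$ on $\T^d$, multiply $G_{s_0}$ and all $K_s$ with $s\le\tau$ by $\chi(x)$, and determine the constants anew from \eqref{eq:ren}. The resulting coefficient $F_\tau^{i,k}[\chi]$ is a polynomial of bounded degree in $\chi$. Write it as $\sum_jF_j(\chi,\dots,\chi)$ with $F_j$ symmetric and $j$-linear.

Take a partition of unity $1=\sum_y\chi_y$, where $y$ runs through a grid of mesh $\asymp\ell_\tau$ and $\chi_y$ is even, smooth at scale $\ell_\tau$, and supported within $O(\ell_\tau)$ of $\pm y$. Put $v_y=(1+|y|/\ell_\tau)^{-d-\sigma(1-\omega)}$, so that $\sum_yv_y\lesssim1$. By \eqref{eq:heat}, the multiplier $\chi_y/v_y$ gives an admissible family, uniformly in $y$. Indeed, for $|y|\gg\ell_\tau$ and $s\le\tau$ the middle integral in \eqref{eq:K}, taken for $\chi_yK_s$, is at most a multiple of
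\[
(\ell_\tau/\ell_s)^d(|y|/\ell_s)^{-d-\sigma(1-\omega)}\lesssim v_y,
\]
and the other two bounds are checked in the same way.

By polarisation, $F_j(\chi_{y_1}/v_{y_1},\dots,\chi_{y_j}/v_{y_j})$ is a fixed linear combination of values $F_\tau^{i,k}[\chi]$, where $\chi$ is a combination of the $\chi_{y_l}/v_{y_l}$ with bounded coefficients. Hence $F_j(\chi_{y_1},\dots,\chi_{y_j})$ satisfies \eqref{eq:L2} with the extra factor $v_{y_1}\cdots v_{y_j}$. The true coefficient is
\[
F_\tau^{i,k}=F_\tau^{i,k}[1]=\sum_j\sum_{y_1,\dots,y_j}F_j(\chi_{y_1},\dots,\chi_{y_j}).
\]
In each summand every edge of a tree carries one of the $\chi_{y_l}$. So if $\psi$ is supported near $x_0$, the summand sees the $\phi_l$ only within $O(\ell_\tau)$ of the points $x_0+\sum_l\epsilon_ly_l$ with $\epsilon_l\in\{0,\pm1\}$. These regions are covered by a bounded number of space-time boxes of scale $\tau$.

\emph{Step 3: the supremum.} Fix a box of scale $\tau$ that contains the support of $\psi$. In each summand, localise the $\phi_l$ to the boxes just described and expand all arguments in Fourier series on their boxes. After scaling, the coefficient of the mode $\mathbf k\in\Z^{1+d}$ is $O((1+|\mathbf k|)^{-r})$, uniformly over the arguments. Using that mode in \eqref{eq:L2} costs $O((1+|\mathbf k|)^2)$. The series converges since $r-2>d+1$.

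All random variables involved lie in Wiener chaoses of order at most $n_I$. By hypercontractivity and Minkowski's inequality, the supremum of $|A^\iota|+(\tau/h)^\theta|\D A|$ over all $\phi_l$ and all $\psi$ in the box has $L^p(\Omega)$-norm at most $Cp^{n_I/2}\tau^{(b-\alpha)(n_i-k)}$ for $p\ge2$. For $k=n_i$ this supremum is deterministic, which fixes $C_0$. For $k<n_i$ we gain a positive power of $\tau$, because $\gamma<b-\alpha$. Markov's inequality with the best $p$ and a union bound over $O(\ell_\tau^{-d})$ boxes give the claim for \eqref{eq:good}.

Finally, $\partial_h^\nu(\varrho_h*\dot W)$ is Gaussian with standard deviation $O(h^{-1-\alpha_0})$. Since $\gamma-b<-\alpha_0$, the Sobolev inequality on each box and the same union bound handle the condition on $\zeta$.
\end{proof}

\begin{cor}\label{cor:count}
Assume Setting~\ref{set1}. Let $\cU$ be the sum of $\ln(2/s)$ over all bad windows, where $s$ is the scale of the window. Let $\Omega_h$ be the event that no window of scale at most $\sqrt h$ is bad. Then $\E e^{p\,\cU}\lesssim1$ for every $p>0$, and $\P(\Omega_h^c)=O(h^\infty)$.
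\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
Only $O(1/s)$ windows of scale $s$ can be bad. Lemma~\ref{lem:bad} thus gives the second claim. Whether such a window is bad depends only on the increments of $W$ within distance $O(s)$ of it. So the windows of one scale split into a bounded number of families of independent events. Apply H\"older's inequality over all families, with exponents $\asymp(j+1)^2$ for $s\in(2^{-j-1},2^{-j}]$. By independence within each family,
\[
\ln\E e^{p\,\cU}\lesssim\sum_{j\ge0}2^j\exp\big(Cp(j+1)^3-2^{cj}\big)<\infty.\qedhere
\]
\end{proof}

\section{Strong convergence results for truncated exponential Euler approximations}\label{sec3}

The pathwise analysis uses the following notation.

\begin{setting}\label{set2}
Assume Setting~\ref{set1}, and let $X^h,Y^h$ be given by \eqref{eq:mol} and \eqref{eq:scheme}. Let $u$ be a smooth extension of $t\mapsto S_t\xi$ to $\R$ that is bounded together with all its derivatives. Let $\hat f=\tilde P_h(X^h)\mu$ for $(\mathrm{Mol}_h)$. For $(\mathrm{Eul}_h)$ let $\hat f$ have the $\mu$-density $\mathbf 1_{\{\|Y^h_n\|_{L^2}\le1/h\}}P_h(Y_n^h)$ at time $nh$. For $s\in\cD$ put
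\[
f=\zeta+\hat f,\qquad\phi=u+Gf,\qquad\phi_s=u+(G-G_s)f,\qquad\cK_s=G_{2s}-G_s,
\]
\[
F_s(\varphi)=\textstyle\sum_{i\le I}\sum_kF_s^{i,k}(\varphi,\dots,\varphi),\qquad R_s=f-F_s(\phi_s),\qquad v=(G\hat f)(t_*).
\]
\end{setting}

Equation \eqref{eq:mol} has a global smooth solution by the maximum principle, and $\phi=X^h$ on $[0,t_*]$. For the scheme, $\Pi_M\phi(nh)=Y_n^h$ if $0\le nh\le t_*$. The functions $\phi_s$ are smooth and satisfy $\phi_s=\phi_{2s}+\cK_sf$. By \eqref{eq:heat} and \eqref{eq:test}, every distribution $f'$ satisfies
\begin{equation}\label{eq:Kf}
|\cK_sf'|_{s,t}\lesssim[f']_{s,[t-4s,t]} .
\end{equation}

\subsection{Bounds for the remainders}

The first lemma shows that the truncated effective force describes the true force wherever the fields are small and the windows are good.

\begin{lemma}\label{lem:rem}
Assume Setting~\ref{set2}. There are $L,m_*>0$ such that the following holds for small $h$. Let $\tau\in\cD$, $\tau^\gamma\le m\le m_*$, and $J=[t_1,t_2]$, and assume that all windows of scale at most $\tau$ that meet $J$ are good. For $s\in\cD$ with $s\le\tau$ put $m_s=m(s/\tau)^\gamma$ and $J^s=[t_1+Ls,t_2]$. Assume that
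\begin{equation}\label{eq:H}
|\phi_s|_{s,J}\le m_s\ \text{ for these }s,\qquad\text{and, if the noise is mollified,}\quad s_0^b\sup_{J\times\T^d}|\phi|\le m_{s_0}.
\end{equation}
\begin{enumerate}[(i)]
\item We have $[\hat f]_{s,J^s}\lesssim m_s^q$ and $[f+\lambda\phi_s^q\mu]_{s,J^s}\lesssim m_s^{2q-1}+s^\gamma$. On $J^{s_0}\cap[0,t_*)$ the density of $\hat f$ is $O(s_0^{-1-b}m_{s_0}^q)$, and the indicator in \eqref{eq:scheme} equals one.
\item Suppose that both regularisations satisfy \eqref{eq:H}, and that $|\D\phi_s|_{s,J}\le\varepsilon_s:=\varepsilon(s/\tau)^{\gamma-\theta}$ for these $s$, where $\varepsilon\ge m(h/\tau)^\theta$. Then $[\D\hat f]_{s,J^s}\lesssim m_s^{q-1}\varepsilon_s$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:rem}]
A function on a time interval of length at least $s$ can be extended to $\R$ with a comparable norm $|\cdot|_s$. Since the effective forces are causal and have range $O(s)$, we may therefore use \eqref{eq:good} with the norms of the arguments taken on the given interval enlarged into the past by $O(s)$. We choose $L$ larger than the total enlargement in one step below, divided by $s$.

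We have $s^\gamma\le m_s$ and $(h/s)^\theta m_s\le\varepsilon_s$. So \eqref{eq:good} and \eqref{eq:Kf} give the following rule. Any composition of the $F_s^{i',k'}$, $F_{2s}^{i',k'}$, and $\cK_s$ of total order $i$, evaluated at $\phi_s$, has size $O(m_s^{n_i})$. Under the assumptions of (ii), changing one factor at a time shows that its difference has size $O(m_s^{n_i-1}\varepsilon_s)$.

Since $F_s^{0,0}=\zeta$ and $F_s^{1,q}(\varphi,\dots,\varphi)=-\lambda\varphi^q\mu$, the bounds on $[\cdot]_{s,J^s}$ in (i) and (ii) follow once we show, for a constant $A$, that
\begin{equation}\label{eq:R}
[R_s]_{s,J^s}\le Am_s^{\bar n},\qquad[\D R_s]_{s,J^s}\le Am_s^{\bar n-1}\varepsilon_s .
\end{equation}

Let $s=s_0$. Here $\varepsilon_s\ge m_s$, so it suffices to prove $[R_s]_{s,J^s}\lesssim m_s^{\bar n}$.

In the mollified case $f$ is the value of $\bF(\phi)$ at $g=1$, and \eqref{eq:eff} implies the formal identity $\bF(\phi)=\bF_s(\phi-G_s\bF(\phi))$. Thus $R_s=f-F_s(\phi-G_sf)$ is a finite sum of trees of orders $i>I$. We have $|c_{i,k}|\lesssim h^{e(i,1,k)}$, the kernel $G_s$ has mass $O(s)$, and $\phi$ and $\zeta$ are bounded pointwise. Each tree is therefore $O(s^{-1-b}m_s^{n_i})$ pointwise.

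In the Euler case $\phi_s=\phi$ at the times $nh$ and $nh-h/2$, and $\phi(nh)=S_{h/2}\phi(nh-h/2)$ for $n\ge1$. The choice of $M$ gives
\begin{equation}\label{eq:proj}
\|(1-\Pi_M)S_{h/2}\|_{H^{-d}\to L^\infty}+\|(1-\Pi_M)\xi\|_\infty=O(h^\infty).
\end{equation}
Hence $\|Y_n^h-\phi(nh)\|_\infty=O(h^\infty)$ for $nh\in J^s\cap[0,t_*)$. In particular $\|Y_n^h\|_\infty\le2s^{-b}m_s\le1/h$, so the indicator equals one. The density of $R_s$ is $P_h(Y_n^h)-P_h(\phi(nh))=O(h^\infty)$, which suffices since $m_s\ge s^\gamma$. In both cases the bounds on the $c_{i,k}$ also give the asserted bound on the density of $\hat f$.

Now assume \eqref{eq:R} for some $s\le\tau/2$. From $\phi_{2s}=\phi_s-\cK_sf$ we get
\begin{equation}\label{eq:Rrec}
R_{2s}=R_s+F_s(\phi_s)-F_{2s}\big(\phi_s-\cK_sF_s(\phi_s)-\cK_sR_s\big).
\end{equation}
By \eqref{eq:eff}, $\bF_s(\varphi)=\bF_{2s}(\varphi-\cK_s\bF_s(\varphi))$ as formal series. So, among the terms in \eqref{eq:Rrec} that do not contain $R_s$, those of order at most $I$ cancel. Every term that contains $\cK_sR_s$ has further factors of total size $O(m_s^{q-1})$, provided that $Am_*^{\bar n-1}\le1$. With \eqref{eq:double} we obtain
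\begin{align*}
[R_{2s}]_{2s,J^{2s}}&\le\big((C_1+Cm^{q-1})A+C\big)m_s^{\bar n},\\
[\D R_{2s}]_{2s,J^{2s}}&\le\big((C_1+Cm^{q-1})A+C\big)m_s^{\bar n-1}\varepsilon_s,
\end{align*}
where $C$ does not depend on $A$. Choose $A$ large and then $m_*$ small. The prefactor is then at most $4C_1A$, and \eqref{eq:I} gives \eqref{eq:R} at the scale $2s$.
\end{proof}

\subsection{A priori bounds on a random time scale}

For constants $\Lambda\ge2L+200$ and $\tau_*\in(0,1/4]$, to be chosen, define
\begin{equation}\label{eq:rho}
\rho(t)=\tau_*\wedge\min\Big\{s+\frac{\operatorname{dist}(t,J)}{4\Lambda}\colon J\text{ is a bad window of scale }s\Big\}.
\end{equation}
This function is Lipschitz with constant $1/(4\Lambda)$. On $\Omega_h$ it is at least $\sqrt h$, if $h\le\tau_*^2$. Let $\tau(t)$ be the element of $\cD$ in $(\rho(t)/4,\rho(t)/2]$, and put
\[
J_t=[t-\Lambda\rho(t),t],\qquad J_t'=[t-\Lambda\rho(t)/2,t].
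\]
On $J_t$ we have $\frac34\rho(t)\le\rho\le\frac54\rho(t)$. All windows of scale at most $\tau(t)$ that meet $J_t$ are good, since otherwise \eqref{eq:rho} would give $\rho(t)\le\frac34\rho(t)$.

\begin{lemma}\label{lem:apriori}
Assume Setting~\ref{set2}. For every sufficiently small $m>0$ there are $\Lambda,\tau_*,h_0$ with $\tau_*^\gamma\le m^{2q-1}$ such that the following holds on $\Omega_h$, for $h\le h_0$ and both regularisations. If $t\le t_*+\rho(t_*)$, $s\in\cD$, and $s\le\rho(t)$, then
\begin{equation}\label{eq:apriori}
|\phi_s|_{s,t}\le m\,(s/\rho(t))^\gamma .
\end{equation}
In the mollified case we also have $s_0^b\|\phi(t)\|_\infty\le m(s_0/\rho(t))^\gamma$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:apriori}]
We choose, in this order, a small number $\kappa$, a large integer $j$, and then $m$, $\Lambda$, $\tau_*$, $h_0$. Constants without a subscript are independent of all of these.

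For $t\le0$ we have $\phi_s=\phi=u$, and the claim holds for small $\tau_*$ because $\gamma<b$. Suppose that it fails, and let $t_0\ge0$ be the infimum of the times of failure. Write $\rho=\rho(t_0)$ and $\tau=\tau(t_0)$. We show that the bounds hold at $t_0$ with $m/2$ in place of $m$ and for all $s\le2\rho$. By continuity this is a contradiction.

Lemma~\ref{lem:rem} applies on $J_{t_0}$. Together with \eqref{eq:double} it gives
\begin{equation}\label{eq:fsmall}
[f]_{s,J'_{t_0}}\lesssim m^q(s/\tau)^\gamma\qquad\text{for }s\in\cD,\ s\le8\tau.
\end{equation}

\emph{Step 1: an approximate equation.} Let $s_1=2^{-j}\tau$. It belongs to $\cD$ for small $h$, since $\tau\ge\sqrt h/4$. Let $Q_s$ be the convolution with the probability density $-s^{-1}\eta'(t/s)\Gamma(t,x)$. Then
\begin{equation}\label{eq:Q}
Q_sG=G-G_s,\qquad\big(\partial_t+(-\Delta)^{\sigma/2}\big)\phi_s=Q_sf\quad\text{for }t\ge0 .
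\end{equation}
Note that $1+b=qb$. On $[t_0-\Lambda\rho/3,t_0]$, the estimates \eqref{eq:Kf}, \eqref{eq:fsmall}, \eqref{eq:test}, and Lemma~\ref{lem:rem}(i) give
\[
|\phi_{s_1}-\phi_\tau|\le C_jm^q\tau^{-b},\qquad|Q_{s_1}f|\le C_jm^q\tau^{-qb},\qquad|Q_{s_1}(f+\lambda\phi_{s_1}^q\mu)|\le C_jm^{2q-1}\tau^{-qb}.
\]
Put $J''=[t_0-\Lambda\rho/4,t_0]$. The function $\phi_\tau$ varies on the scale $\tau=2^js_1$. At times in $J''\cap[2s_1,t_*]$ we have $Q_{s_1}\mu=1+O(h/s_1)$, and hence, by \eqref{eq:heat},
\[
|Q_{s_1}(\phi_\tau^q\mu)-\phi_\tau^q|\le C\,(o_j+h/s_1)\,m^q\tau^{-qb},
\]
where $o_j\to0$ as $j\to\infty$. Put $y_*=\kappa m\tau^{-b}$. Taking $j$ large, then $m$ small, and finally $h$ small, we arrive at
\begin{equation}\label{eq:approx}
|Q_{s_1}f+\lambda\phi_{s_1}^q|\le\tfrac\lambda2y_*^q\qquad\text{on }J''\cap[2s_1,t_*].
\end{equation}

\emph{Step 2: the maximum principle.} Let $y(t)=\|\phi_{s_1}(t)\|_\infty$. Since $\sigma\le2$ and $q$ is odd, \eqref{eq:Q} and \eqref{eq:approx} show that on $J''\cap[2s_1,t_*]$ the upper derivative of $y$ is at most $-\lambda y^q/2$ whenever $y\ge y_*$.

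On the parts of $J''$ in $[0,2s_1]$ and $[t_*,t_*+2s_1]$, the total increase of $y$ is at most $C_jm^q\tau^{-b}\le y_*$. After time $t_*+2s_1$ it does not increase, because $Q_{s_1}f=0$ there. For $t\le0$ we have $y\le\sup|u|\le y_*$ if $\tau_*$ is small.

If $0\in J''$, it follows that $y\le2y_*$ on $J''$. If not, note that $t_0\le t_*+2\rho$. The damping then acts for a time of at least $(\Lambda/4-10)\rho$ before $t_0-8\rho$. A solution of $y'=-\lambda y^q/2$ is at most $(\lambda(q-1)t/2)^{-b}$ after time $t$, whatever its initial value. Hence, for large $\Lambda$, in both cases
\begin{equation}\label{eq:ysmall}
y\le2\kappa m\tau^{-b}\qquad\text{on }[t_0-8\rho,t_0].
\end{equation}

\emph{Step 3: derivatives and smaller scales.} Let $\bar\tau=8\tau\in(2\rho,4\rho]$. By \eqref{eq:Q},
\[
\phi_{\bar\tau}=u+Q_{\bar\tau}(\phi_{s_1}-u)+Q_{\bar\tau}G_{s_1}f.
\]
The kernel of $Q_{\bar\tau}G_{s_1}$ is $\Gamma$ times a function of $t$ that is supported in $[\bar\tau,4\bar\tau]$ and is bounded and smooth at scale $\bar\tau$, uniformly in $j$. So \eqref{eq:ysmall}, \eqref{eq:test}, and \eqref{eq:fsmall} give $|\phi_{\bar\tau}|_{\bar\tau,t_0}\lesssim\kappa m+m^q$.

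For $s\le\bar\tau$ we have $\phi_s=\phi_{\bar\tau}+\sum_{s\le s'<\bar\tau}\cK_{s'}f$, where $s'$ runs through $\cD$. Since $\gamma<b$,
\[
|\phi_s|_{s,t_0}\lesssim(s/\tau)^b(\kappa m+m^q)+\sum_{s\le s'<\bar\tau}(s/s')^bm^q(s'/\tau)^\gamma\lesssim(\kappa m+m^q)(s/\rho)^\gamma .
\]
In the mollified case $\phi=\phi_{s_0}+G_{s_0}f$, and the pointwise bounds on $\hat f$ and $\zeta$ give the same estimate for $s_0^b\|\phi(t_0)\|_\infty$. For small $\kappa$ and $m$ this is the improvement we wanted.
\end{proof}

\subsection{Pathwise and strong error bounds for two regularisations}

We measure errors in the norm $\|w\|_{\cC^{-a}}=\sup_{0<s\le1}s^{\alpha_0}\|S_sw\|_\infty$. It dominates the $H^{-\beta}$-norm for every $\beta>a$, because $\|w\|_{H^{-\beta}}^2\asymp\int_0^1s^{2\beta/\sigma}\|S_sw\|_{L^2}^2\,ds/s$.

\begin{lemma}\label{lem:path}
Assume Setting~\ref{set2}. There is $C>0$ such that, for small $h$, $\|\D v\|_{\cC^{-a}}\le Ch^\theta e^{C\cU}$ on $\Omega_h$.
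\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:path}]
Take $m,\Lambda,\tau_*$ from Lemma~\ref{lem:apriori}, and put
\[
\cE(t)=h^\theta\rho(t)^{-\theta}\exp\Big(\int_{-1}^t\frac{dt'}{\rho(t')}\Big).
\]
\emph{Step 1.} We claim that, if $m$ is small,
\begin{equation}\label{eq:claim}
|\D\phi_s|_{s,t}\le\cE(t)(s/\rho(t))^{\gamma-\theta}\qquad\text{for }t\le t_*+\rho(t_*),\ s\in\cD,\ s\le\rho(t).
\end{equation}
The left side vanishes for $t\le0$. Assume that \eqref{eq:claim} holds before some time $t_0\ge0$. In this step constants do not depend on $m,\Lambda,\tau_*$.

For $t\le t_0$ we apply Lemma~\ref{lem:rem}(ii) on $J_t$ with $\varepsilon=C\cE(t)$. We also use \eqref{eq:good} for $\D\zeta$, the inequality $\tau_*^\gamma\le m^{q-1}$, and \eqref{eq:double}. For $s\le8\tau(t)$ this gives
\begin{equation}\label{eq:Df}
[\D\hat f]_{s,J_t'}\lesssim m^{q-1}\cE(t)\Big(\frac s{\rho(t)}\Big)^{q\gamma-\theta},\qquad
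[\D f]_{s,J_t'}\lesssim m^{q-1}\cE(t)\Big(\frac s{\rho(t)}\Big)^{\gamma-\theta}.
\end{equation}
Let $\bar\tau=8\tau(t_0)$. The kernel of $G-G_{\bar\tau}$, seen from time $t_0$, is supported in times $t\le t_0-\bar\tau$. There it is smooth at the scale $t_0-t\gtrsim\rho(t)$. Cut it by a partition of unity in time whose local scale is $\rho(t)$, and apply \eqref{eq:test} and \eqref{eq:Df} to each piece. We obtain
\begin{equation}\label{eq:top}
|(G-G_{\bar\tau})\D f|_{\bar\tau,t_0}\lesssim m^{q-1}\rho(t_0)^b\int_{-1}^{t_0}\cE(t)\rho(t)^{-b}\frac{dt}{\rho(t)}\lesssim m^{q-1}\cE(t_0).
\end{equation}
The last inequality holds because the logarithmic derivative of $\cE\rho^{-b}$ is at least $1/(2\rho)$.

Now add the terms $\cK_{s'}\D f$ as in Step 3 of the previous proof, using $\gamma-\theta<b$. This gives
\[
|\D\phi_s|_{s,t_0}\lesssim m^{q-1}\cE(t_0)(s/\rho(t_0))^{\gamma-\theta}\qquad\text{for }s\le2\rho(t_0).
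\]
For small $m$ this improves \eqref{eq:claim} by a factor of two, and continuity proves the claim. We now fix $m,\Lambda,\tau_*$.

\emph{Step 2.} The bound \eqref{eq:top} also holds with $\hat f$ in place of $f$. Let $t\in[t_*,t_*+\rho(t_*)]$ and $s\in\cD$ with $s\le\rho(t_*)/2$. The first estimate in \eqref{eq:Df} and \eqref{eq:e4} give
\begin{equation}\label{eq:nl}
\|(G-G_s)\D\hat f(t)\|_\infty\lesssim\cE(t)\rho(t)^{-b}\Big(1+\sum_{s\le s'<8\tau(t)}\Big(\frac{s'}{\rho(t)}\Big)^{q\gamma-\theta-b}\Big)\lesssim\cE(t)\rho(t)^{-b}s^{-\alpha_0}.
\end{equation}
The force vanishes from time $t_*$ on. Therefore
\[
S_{2s}v=(G-G_s)\hat f\,(t_*+2s),
\]
and \eqref{eq:nl} bounds $s^{\alpha_0}\|S_{2s}\D v\|_\infty$. Since $\|S_s\D v\|_\infty$ is nonincreasing in $s$, this controls the part $s\ge2s_0$ of the norm, up to a factor $C\rho(t_*)^{-\alpha_0}$.

For $s<2s_0$ write $v=(G-G_{s_0})\hat f(t_*)+G_{s_0}\hat f(t_*)$. The difference of the first terms is covered by \eqref{eq:nl}. For each regularisation, Lemma~\ref{lem:rem}(i) and \eqref{eq:e4} give
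\[
s_0^{\alpha_0}\|G_{s_0}\hat f(t_*)\|_\infty\lesssim s_0^{\alpha_0-b}(s_0/\rho(t_*))^{q\gamma}\lesssim h^\theta\rho(t_*)^{-q\gamma}.
\]
Altogether,
\[
\|\D v\|_{\cC^{-a}}\lesssim h^\theta(\inf\rho)^{-C}\exp\Big(\int_{-1}^{T+1}\frac{dt}{\rho(t)}\Big).
\]
By \eqref{eq:rho} we have $1/\inf\rho\lesssim e^{\cU}$. A bad window of scale $s$ adds at most $C\ln(2/s)$ to the last integral, so that the integral is at most $C(1+\cU)$.
\end{proof}

\begin{prop}\label{prop:pair}
Assume Setting~\ref{set2} and let $p\in[1,\infty)$. Then $\|\D v\|_{L^p(\Omega;\cC^{-a})}\lesssim h^\theta$ for small $h$, uniformly in $t_*\in(0,T]$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:pair}]
On $\Omega_h$ the claim follows from Lemma~\ref{lem:path} and Corollary~\ref{cor:count}. Since $\P(\Omega_h^c)=O(h^\infty)$, it remains to show that $\|v\|_{L^{2p}(\Omega;L^\infty)}\lesssim h^{-C}$ for each regularisation.

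The coefficients of both polynomials are $O(h^{-1})$ by Proposition~\ref{prop:cum}. For the scheme, the indicator restricts the nonlinearity to trigonometric polynomials with $\|Y_n^h\|_\infty\lesssim M^{d/2}/h$. Hence $\|v\|_\infty\lesssim h^{-C}$ surely. For \eqref{eq:mol} we have $\operatorname{sgn}(y)\tilde P_h(y)\lesssim h^{-C}$ for all $y\in\R$. The maximum principle gives $\|X_t^h\|_\infty\lesssim h^{-C}+\sup|\zeta|$ for $t\le t_*$, and every $L^p(\Omega)$-norm of $\sup|\zeta|$ is polynomially bounded in $1/h$.
\end{proof}

\subsection{Strong convergence rates in the full subcritical regime}

Let $O_t=\int_0^tS_{t-t'}\,dW_{t'}$ and $O_n^h=\sum_{l=0}^{n-1}S_{(n-l)h}(W_{(l+1)h}-W_{lh})$. The main result says that the error of the scheme is the error $O_{nh}-O_n^h$ for the linear equation, up to a term of order almost $h^{\theta_0}$.

\begin{theorem}\label{thm:main}
Let $d\in\N$, let $\sigma\in(0,2]$ with $\sigma\le d$, and let $q\ge3$ be odd with $(q-1)(d-\sigma)<2\sigma$. Let $a=(d-\sigma)/2$, $\lambda,T>0$, and $\xi\in C^\infty(\T^d)$. Let $\theta_0,\tilde P_h,P_h$ be as in Setting~\ref{set1}, for any choice of the numbers $\mathfrak a_{i,k}$, and let $X^h,Y^h$ be given by \eqref{eq:mol} and \eqref{eq:scheme}. Then there is a process $(X_t)_{t\in[0,T]}$ such that for every $p\in[1,\infty)$,
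\begin{enumerate}[(i)]
\item $X_t^h\to X_t$ in $L^p(\Omega;H^{-\beta})$ as $h\to0$, for all $t\in[0,T]$ and $\beta>a$,
\item for every $\theta\in(0,\theta_0)$ there are $C,h_0>0$ such that for $h\le h_0$,
\[
\Big(\E\max_{0\le nh\le T}\big\|(X_{nh}-Y_n^h)-(O_{nh}-O_n^h)\big\|_{\cC^{-a}}^p\Big)^{1/p}\le Ch^\theta,
\]
\item the probability that the indicator in \eqref{eq:scheme} vanishes for some $n$ with $nh<T$ is $O(h^\infty)$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\tilde v^h_t$ and $v_t^h$ for the variable $v$ with $t_*=t$, for $(\mathrm{Mol}_h)$ and $(\mathrm{Eul}_h)$ respectively, and let both be zero for $t=0$. Apply Proposition~\ref{prop:pair} to pairs of mollifications and sum over successive halvings of $h$. This shows that $\tilde v_t^h$ converges in $L^p(\Omega;\cC^{-a})$ to a limit $v_t$, at the rate $h^\theta$. One more application, to $(\mathrm{Mol}_h)$ and $(\mathrm{Eul}_h)$, gives
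\begin{equation}\label{eq:v}
\sup_{t\le T}\|v_t-v_t^h\|_{L^p(\Omega;\cC^{-a})}\lesssim h^\theta .
\end{equation}
Put $X_t=S_t\xi+O_t+v_t$. We have $X_t^h=S_t\xi+G\zeta(t)+\tilde v_t^h$. Each Fourier mode of the Gaussian variable $G\zeta(t)$ converges in $L^2(\Omega)$ to that of $O_t$, and its variance is $O((1+|k|)^{-\sigma})$, uniformly in $h$. Since $2\beta+\sigma>d$, dominated convergence and the equivalence of Gaussian moments prove (i).

Next, $Y_n^h=\Pi_M(S_{nh}\xi+O_n^h+v_{nh}^h)$. Every summand of $O_n^h$ and of $v_{nh}^h$ contains the factor $S_h$. By \eqref{eq:proj} and the bound on the truncated nonlinearity in the previous proof, removing $\Pi_M$ causes an error $O(h^\infty)$ in $L^p(\Omega;L^\infty)$. So \eqref{eq:v} gives the estimate in (ii) for each fixed $n$. Taking the maximum costs a factor $O(h^{-1/p})$. This loss is harmless, since $p$ can be taken arbitrarily large and $\theta$ arbitrarily close to $\theta_0$.

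Finally, take $t_*=T$. By Lemmas~\ref{lem:apriori} and \ref{lem:rem}(i), all indicators equal one on $\Omega_h$. Corollary~\ref{cor:count} gives (iii).
\end{proof}

The scheme does not involve $\varrho$, so (ii) shows that $X$ does not depend on the mollifier. By (iii) and the Borel-Cantelli lemma, the scheme without the indicator almost surely agrees with \eqref{eq:scheme} on $[0,T]$ for $h=T/N$ and all large $N$. The truncation thus acts only on rare events, and it is such events that cause the divergence in Theorem~\ref{thm:old}.

\begin{cor}\label{cor:sharp}
Under the assumptions of Theorem~\ref{thm:main}, Item (ii) of Theorem~\ref{thm:intro} holds.
\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
Choose $\theta$ with $(\beta-a)/\sigma<\theta<\theta_0$. We work in the real Fourier basis and put $\lambda_k=|2\pi k|^\sigma$. The zero mode of $O_{nh}-O_n^h$ vanishes, and the mode $k\ne0$ has variance at most $(2\lambda_k)^{-1}\min\{1,\lambda_kh\}^2$. Since $a<\beta<a+\sigma$,
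\[
\E\|O_{nh}-O_n^h\|_{H^{-\beta}}^2\lesssim\sum_{k\ne0}|k|^{-2\beta-\sigma}\min\{1,|k|^\sigma h\}^2\lesssim h^{2(\beta-a)/\sigma}.
\]
The equivalence of Gaussian moments and Theorem~\ref{thm:main}(ii) give the upper bound. The middle inequality holds because $Y_N^h$ is a function of $W_h,\dots,W_{Nh}$.

For the lower bound let $Z$ be any function of $W_h,\dots,W_{Nh}$. Then so is $Z'=Z-Y_N^h+O_N^h$. By Theorem~\ref{thm:main}(ii),
\[
\|X_T-Z\|_{L^2(\Omega;H^{-\beta})}\ge\|O_T-Z'\|_{L^2(\Omega;H^{-\beta})}-Ch^\theta.
\]
Given $W_h,\dots,W_{Nh}$, the conditional variance of the mode $k$ of $O_T$ is at least the contribution of the last time step. For $\lambda_kh\ge4$ this contribution is
\[
\int_0^he^{-2\lambda_kt}dt-\frac1h\Big(\int_0^he^{-\lambda_kt}dt\Big)^2\ge\frac{1-e^{-8}}{2\lambda_k}-\frac1{\lambda_k^2h}\ge\frac1{5\lambda_k}.
\]
Hence $\E\|O_T-Z'\|_{H^{-\beta}}^2\gtrsim\sum_{\lambda_kh\ge4}|k|^{-2\beta-\sigma}\gtrsim h^{2(\beta-a)/\sigma}$. As $\theta>(\beta-a)/\sigma$ and $p\ge2$, the lower bound follows for large $N$.
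\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AGK} L. Anzeletti, M. Gerencs\'er, H. Kremp. Overcoming the spatial order barrier for nonlinear SPDEs with additive space-time white noise. arXiv:2608.28727.
\bibitem{BHJKLS} M. Beccari, M. Hutzenthaler, A. Jentzen, R. Kurniawan, F. Lindner, D. Salimova. Strong and weak divergence of exponential and linear-implicit Euler approximations for stochastic partial differential equations with superlinearly growing nonlinearities. arXiv:1903.06066.
\bibitem{BGJK} S. Becker, B. Gess, A. Jentzen, P. E. Kloeden. Strong convergence rates for explicit space-time discrete numerical approximations of stochastic Allen-Cahn equations. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 11 (2023).
\bibitem{BJ} S. Becker, A. Jentzen. Strong convergence rates for nonlinearity-truncated Euler-type approximations of stochastic Ginzburg-Landau equations. \emph{Stochastic Process. Appl.} 129 (2019).
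\bibitem{BCH} C.-E. Br\'ehier, J. Cui, J. Hong. Strong convergence rates of semidiscrete splitting approximations for the stochastic Allen-Cahn equation. \emph{IMA J. Numer. Anal.} 39 (2019).
\bibitem{BCCH} Y. Bruned, A. Chandra, I. Chevyrev, M. Hairer. Renormalising SPDEs in regularity structures. \emph{J. Eur. Math. Soc.} 23 (2021).
\bibitem{BN} Y. Bruned, U. Nadeem. Convergence of space-discretised gKPZ via regularity structures. arXiv:2207.09946.
\bibitem{CLL} T. Cass, C. Litterer, T. Lyons. Integrability and tail estimates for Gaussian rough differential equations. \emph{Ann. Probab.} 41 (2013).
\bibitem{CH} A. Chandra, M. Hairer. An analytic BPHZ theorem for regularity structures. arXiv:1612.08138.
\bibitem{CMW} A. Chandra, A. Moinat, H. Weber. A priori bounds for the $\Phi^4$ equation in the full sub-critical regime. arXiv:1910.13854.
\bibitem{CG} I. Chevyrev, M. Gubinelli. Large field problem in coercive singular PDEs. Preprint (2025).
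\bibitem{DG} A. M. Davie, J. G. Gaines. Convergence of numerical schemes for the solution of parabolic stochastic partial differential equations. \emph{Math. Comp.} 70 (2001).
\bibitem{DGK} A. Djurdjevac, M. Gerencs\'er, H. Kremp. Higher order approximation of nonlinear SPDEs with additive space-time white noise. Preprint (2024).
\bibitem{Duch} P. Duch. Flow equation approach to singular stochastic PDEs. arXiv:2109.11380.
\bibitem{DGR} P. Duch, M. Gubinelli, P. Rinaldi. Parabolic stochastic quantisation of the fractional $\Phi^4_3$ model in the full subcritical regime. arXiv:2303.18112.
\bibitem{DHYZ} P. Duch, M. Hairer, J. Yi, W. Zhao. Ergodicity of infinite volume $\Phi^4_3$ at high temperature. arXiv:2508.07776.
\bibitem{EH} D. Erhard, M. Hairer. Discretisation of regularity structures. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55 (2019).
\bibitem{EW} S. Esquivel, H. Weber. A priori bounds for the dynamic fractional $\Phi^4$ model on $\mathbb T^3$ in the full subcritical regime. Preprint (2024).
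\bibitem{Hairer} M. Hairer. A theory of regularity structures. \emph{Invent. Math.} 198 (2014).
\bibitem{HM} M. Hairer, K. Matetski. Discretisations of rough stochastic PDEs. \emph{Ann. Probab.} 46 (2018).
\bibitem{HJK} M. Hutzenthaler, A. Jentzen, P. E. Kloeden. Strong and weak divergence in finite time of Euler's method for stochastic differential equations with non-globally Lipschitz continuous coefficients. \emph{Proc. R. Soc. A} 467 (2011).
\bibitem{JP} A. Jentzen, P. Pu\v{s}nik. Strong convergence rates for an explicit numerical approximation method for stochastic evolution equations with non-globally Lipschitz continuous nonlinearities. \emph{IMA J. Numer. Anal.} 40 (2020).
\bibitem{Kup} A. Kupiainen. Renormalization group and stochastic PDEs. \emph{Ann. Henri Poincar\'e} 17 (2016).
\bibitem{LQ} Z. Liu, Z. Qiao. Strong approximation of monotone stochastic partial differential equations driven by white noise. \emph{IMA J. Numer. Anal.} 40 (2020).
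\bibitem{MWY} T. Ma, L. Wang, H. Yang. Strong convergence rates for full-discrete approximations of the stochastic Allen-Cahn equations on 2D torus. arXiv:2406.03715.
\bibitem{MZ} T. Ma, R. Zhu. Convergence rate for Galerkin approximation of the stochastic Allen-Cahn equations on 2D torus. arXiv:1908.09331.
\bibitem{MoW} A. Moinat, H. Weber. Space-time localisation for the dynamic $\Phi^4_3$ model. \emph{Comm. Pure Appl. Math.} 73 (2020).
\bibitem{MW} J.-C. Mourrat, H. Weber. The dynamic $\Phi^4_3$ model comes down from infinity. \emph{Comm. Math. Phys.} 356 (2017).
\bibitem{PW} G. Parisi, Y. S. Wu. Perturbation theory without gauge fixing. \emph{Sci. Sinica} 24 (1981).
\bibitem{Pol} J. Polchinski. Renormalization and effective Lagrangians. \emph{Nuclear Phys. B} 231 (1984).
\bibitem{Wang} X. Wang. An efficient explicit full-discrete scheme for strong approximation of stochastic Allen-Cahn equation. \emph{Stochastic Process. Appl.} 130 (2020).
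\bibitem{ZZ} R. Zhu, X. Zhu. Lattice approximation to the dynamical $\Phi^4_3$ model. \emph{Ann. Probab.} 46 (2018).
\end{thebibliography}
\end{document}
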